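\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Expanding Ricci Solitons Asymptotic to Arbitrary Cones over the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every Riemannian cone over $S^3$, or over a spherical space form $S^3/\Gamma$, is the asymptotic cone of an end of a complete gradient expanding Ricci soliton. No curvature, symmetry or smallness assumption is made on the link. The soliton is diffeomorphic to $\R^4$, respectively $\R^4/\Gamma$, unless it has further ends. The proof is a degree argument for a modified soliton equation, which agrees with the true one up to a large distance from the conical end and approximates three-dimensional Ricci flow beyond that distance. Properness follows from Perelman's finite extinction theorem.
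\end{abstract}

\tableofcontents

\section{Introduction}

A four-dimensional Ricci flow can develop a singularity modelled on a cone \cite{FIK03,Bam20c}. The natural candidates for continuing the flow are gradient expanding solitons asymptotic to that cone \cite{GS18}. It is therefore a basic problem to decide which cones occur as asymptotic cones of such solitons.

Lott and Wilson \cite{LW17} showed that there is no obstruction at the level of formal expansions. Complete solitons are known to exist for cones with positive curvature operator \cite{SS13,Der16}, for K\"ahler cones with a smooth canonical model \cite{CD20}, and for many cones with homogeneous links \cite{BDGW15,NW24}. Bamler and Chen \cite{BC23} developed a degree theory in dimension four. They used it to find an expanding soliton on $\R^4/\Gamma$ asymptotic to any cone over $S^3/\Gamma$ with nonnegative scalar curvature. See \cite{BCC26,DOS26} for recent related work.

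The sign of the scalar curvature enters \cite{BC23} only through properness, and Bamler and Chen ask whether it can be dropped. Rajan \cite{Raj25} dropped it for solitons invariant under $\mathrm{SO}(3)\times\mathrm{SO}(2)$, where the equation is an ODE, and computed the resulting degrees. In this paper we drop it with no symmetry at all, at the price of allowing further ends.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $h$ be any smooth Riemannian metric on $S^3$. There is a complete connected gradient expanding Ricci soliton $(M^4,g,f)$ with an end smoothly asymptotic to the cone $dr^2+r^2h$. Every compact subset of $M$ embeds in $\R^4$, and if $M$ has only one end, then it is diffeomorphic to $\R^4$.

If $h$ is invariant under a finite group $\Gamma\subset\mathrm{O}(4)$, then all of this holds $\Gamma$-equivariantly.
\end{thm}

Passing to the quotient, we find that the only possible obstruction in the question of Bamler and Chen for $D^4/\Gamma$ is a second end.

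\begin{cor}\label{cor:main}
Every cone over a spherical space form $S^3/\Gamma$ is the asymptotic cone of a gradient expanding soliton on $\R^4/\Gamma$, or of one end of a complete gradient expanding soliton orbifold with at least two ends.
\end{cor}

There are no further ends if $R_h>2$ (Lemma \ref{lem:flat}), so the existence theorem of \cite{BC23}, which is the case $R_h\ge6$, is included. We do not know whether further ends can always be avoided, and we do not describe their geometry. Thus the question of \cite{BC23} in its literal, one-ended form remains open.

The difficulty is collapsing. Where its potential is close to the maximum, an expanding soliton is almost Einstein with negative Einstein constant, and nothing evidently prevents it from growing cusps. The same problem appears for Poincar\'e--Einstein metrics \cite{And08}. We do not try to exclude cusps. Instead we change the equation at a large distance from the conical end, so that a long piece of the manifold is forced to become a steady soliton with a very large drift. The level sets of its potential then move almost by three-dimensional Ricci flow. Since the manifold is $\R^4$, this flow must die out. By the finite extinction theorem it does so within a bounded time, and this bounds the size of the solution. The modified problem is therefore proper, and its degree modulo $2$ is one. We then move the modification off to infinity.

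The degree argument and the topological exclusion of bubbles follow \cite{And08,CG18,BC23}. Viewing a flow as a limit of solitons in one more dimension goes back to Ilmanen \cite{Ilm94} and, for Ricci flow, to Perelman \cite[\S6]{Per02}. Our noncollapsing and canonical neighborhood arguments adapt those of \cite{Per02}. We also use Bamler's structure theory and the theory of singular Ricci flows \cite{KL17,BK22,BK19}.

In Sections 2 and 3 we collect identities and study conical ends. In Section 4 we introduce the modified equations and show that their solutions converge to true solitons. In Sections 5, 6 and 7 we prove noncollapsing, canonical neighborhoods and the extinction bound. In Section 8 we calculate the degree and prove Theorem \ref{thm:main}. Appendix A contains four computations, Appendix B the local theory of the modified equations, and Appendix C the exclusion of bubbles.

\section{Soliton Identities}

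For a vector field $V$, write $\Ric_V=\Ric+\frac12\mathcal L_Vg$ and $\Delta_V=\Delta-\nabla_V$. An expanding soliton satisfies $\Ric_V=-\frac12g$. In the gradient case we write $V=-\nabla F$, so $F=-f$, and normalize $F$ by
\begin{equation}\label{eq:sol}
\Delta_VF=F,\qquad R+|\nabla F|^2=F-2 .
\end{equation}
Then $\Delta_VR=-R-2|\Ric|^2$ and $\Delta_V|\Rm|\ge-(1+C|\Rm|)|\Rm|$. If the soliton is complete, then $R\ge-2$ \cite{Zha09}, so $|\nabla F|^2\le F$.

For any $V$ we have Bochner's formula
\[
\tfrac12\Delta_V|\nabla b|^2=|\nabla^2b|^2+\langle\nabla\Delta_Vb,\nabla b\rangle+\Ric_V(\nabla b,\nabla b).
\]
Suppose that $\partial_sb+\frac12|\nabla b|^2$ equals a function $\Phi$ of position, up to a constant. Along the trajectories $\alpha'=\nabla b$, which satisfy $\alpha''=\nabla\Phi$ and have Jacobian $J$, we get
\begin{equation}\label{eq:ray}
(\Delta_Vb)'=\Delta_V\Phi-|\nabla^2b|^2-\Ric_V(\alpha',\alpha'),\qquad(\log J)'=\Delta b .
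\end{equation}
For distance and action functions, the resulting upper bounds hold in the barrier sense at cut points. In particular, bounds on $|\Ric_V|$ and $|V|$ give $\Delta d\le3/d+C$ locally, and hence local volume comparison.

The next lemma is proved in Appendix C.

\begin{lem}\label{lem:bubble}
A complete Ricci-flat four-manifold with Euclidean volume growth, all of whose compact subsets embed in $\R^4$, is flat.

Moreover, let $B(x,1)$ be a relatively compact ball of volume at least $1/A$ which embeds in $\R^4$. Suppose that on it $\Ric_V=\lambda g$, with $|V|,|\lambda|,|\nabla\lambda|\le A$. Then $|\Rm|\le C(A)$ on $B(x,\frac12)$.
\end{lem}

For the elliptic systems considered below, bounds on all derivatives then follow by bootstrapping in harmonic coordinates. We use this without further comment.

Now consider a complete steady soliton, with $\Ric+\nabla^2f=0$ and $R=N-|\nabla f|^2$ for a constant $N$. Then $\Delta_{\nabla f}f=-N$, and pulling back by the flow of $\nabla f$ gives a Ricci flow. Perelman's reduced distance based at $x$ is
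\begin{equation}\label{eq:ell}
\ell(y,\tau)=\inf_\alpha\frac1{2\sqrt\tau}\int_0^\tau\sqrt{\tau'}\,\big(|\dot\alpha+\nabla f|^2+R\big)\,d\tau',
\end{equation}
where $\alpha$ runs from $x$ to $y$. The reduced volume is $\int(4\pi\tau)^{-2}e^{-\ell}$. We recall his argument in a form that needs no curvature bound. Put $s=2\sqrt\tau$ and $v=\alpha'(0)$, where a prime on a curve denotes $d/ds$.

\begin{lem}\label{lem:perelman}
\begin{enumerate}
\item[(a)] Along minimizers, $s^{-4}e^{-\ell}J$ is nonincreasing, with initial value $e^{-|v|^2}$.
\item[(b)] $\min\ell(\cdot,\tau)\le2$.
\item[(c)] If the reduced volume tends to $1$ as $\tau\to\infty$, then $\Rm(x)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume $f(x)=0$. Then $\ell=2b/s+f+Ns^2/12$, where $b=\inf\frac12\int(|\alpha'|^2-f)\,ds$. Apply \eqref{eq:ray} with $\Phi=-f/2$ and $z=\Delta b-f'$. Since $|\nabla^2b|^2\ge2\Delta b/s-4/s^2$, we get $(s^2z)'\le Ns^2/2-2sf'+4$. Conservation of energy gives $sb'-b=-sf+\int_0^sf$. Integrating, we find $\Delta b\le4/s+\ell'$, which is (a).

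At a spatial minimum of $\ell$ we have $\Delta b\ge sR/2$ and $\partial_s\ell=sR/4-\ell/s$. Hence $\partial_s\ell\le(4-2\ell)/s$ there, which gives (b).

In case (c), equality holds throughout, so $\nabla^2b=g/s$ along all trajectories. The Riccati equation gives $\Rm(\cdot,v)v=\nabla^2\Phi$ at $x$ for every $v$, so both sides vanish.
\end{proof}

\section{Conical Ends}

Fix $h$ and $\Gamma$. Let $h_\sigma$, $\sigma\in[0,1]$, be the linear path from the unit round metric to $h$. Let $\gamma_\sigma=dr^2+r^2h_\sigma$ on $\R^4$, where $r=|x|$, smoothed invariantly near the origin. All constants may depend on this family, and $\gamma$ denotes one of its members.

\begin{defn}
An expanding soliton $(M,g,V)$ has an \textbf{end asymptotic to $\gamma$} if a closed subset of $M$ can be identified with $\{r\ge r_*\}$ so that $V=-x/2$ and $|\nabla^k(g-\gamma)|=O(r^{-2-k})$ for all $k$.
\end{defn}

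For $i\in\{0,1\}$ let
\[
C^k_i=\{v:(1+r^2)^{i/2}v\in C^{k,1/2}(\R^4)\},\qquad D^k_i=\{v\in C^{k+2}_i:x\cdot\partial v\in C^k_i\}.
\]
Tensors are treated componentwise, and $k=\infty$ denotes the intersection with its Fr\'echet topology. A pair $(g,V)$ on $\R^4$ is \emph{modelled on $\gamma$} if $g-\gamma\in D^\infty_1$ and $V+x/2\in C^\infty_1$. The group $\mathcal G$ of diffeomorphisms $x+\eta$ with $\eta\in D_1^\infty$ acts on such pairs. From now on all data and diffeomorphisms on $\R^4$ are $\Gamma$-equivariant.

By Lemma \ref{lem:lunardi} and the maximum principle, each such pair has a unique map $w:\R^4\to\R^4$ with
\begin{equation}\label{eq:w}
\Delta_Vw=\tfrac12w,\qquad w-x\in D^\infty_1 .
\end{equation}
It gives canonical coordinates near infinity.

\begin{lem}\label{lem:end}
Given $r_0$, there are $r_1,u_0$ and $C_k$ with the following property. Suppose that $(g,V)$ is modelled on $\gamma$, and that on $\{r\ge r_0\}$ it is an expanding soliton with
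\begin{equation}\label{eq:collar}
\tfrac12\gamma\le g\le2\gamma,\qquad|\Rm|\le1,\qquad|V+x/2|\le1 .
\end{equation}
Let $u$ solve $\Delta_Vu=u$ on $\R^4$, with $u-r^2/4$ bounded. Then $u>0$, and $u<u_0$ on $\{r\le r_0\}$. After pulling back by an element of $\mathcal G$, we have on $\{r\ge r_1\}$
\begin{equation}\label{eq:asym}
V=-x/2,\qquad|\nabla^k(g-\gamma)|\le C_kr^{-2-k},\qquad|u-r^2/4-2|\le C_0/r .
\end{equation}
\end{lem}

\begin{proof}
In the coordinates $w$, the metrics $g(x/\sqrt t)$ solve the Ricci--DeTurck flow with flat background near infinity. They have bounded first derivatives and initial value $\gamma$. So they are smooth up to $t=0$, and $\partial^k(V+x/2)=O(r^{-1-k})$. Hence the flow of $V$ is conjugate near infinity to that of $-x/2$ by an element of $\mathcal G$. Extend the conjugacy inward along the two flows. By \eqref{eq:collar} it moves points by at most $2$, so it extends to $\{r\ge r_0+2\}$.

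We obtain a Ricci flow with initial value $\gamma$ and $|\Rm|\le1/t$ for $t\le1$. By \eqref{eq:collar}, balls of radius $r/10$ at large $r$ are relatively compact. Chen's local estimate \cite[Theorem 3.1]{Che09} and the local derivative estimates give $|\nabla^k\Rm|\le C_kr^{-2-k}$. Integrating in $t$ gives the estimate for $g$.

The maximum principle gives $u>0$. Let $m$ be the maximum of $u$ on $\{r\le r_1\}$. For large $r_1$ we have $(\Delta_V-1)r^{-1}\le-r^{-1}$ and $(\Delta_V-1)(r^2/4+2)=O(r^{-2})$ on $\{r\ge r_1\}$. Thus $|u-r^2/4-2|\le(C+m)r_1/r$ there. The maximum principle on $\{r\le2r_1\}$ gives $m\le C+m/2$, and the lemma follows.
\end{proof}

The next lemma is a form of pseudolocality. Our solitons need not have bounded curvature, so we prove it directly; compare \cite{HP26}.

\begin{lem}\label{lem:collar}
There is $r_0$ with the following property. Let $M$ be a complete gradient expanding soliton whose compact subsets embed in $\R^4$, with an end asymptotic to $\gamma$. Extend the coordinates on the end along the flow of $V$. Then $\frac23\gamma\le g\le\frac32\gamma$ and $|\Rm|\le\frac12$ on $\{r\ge r_0/2\}$.
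\end{lem}

\begin{proof}
Let $E_a$ be the component of $\{F\ge a\}$ containing the far part of the end. Let $a_1\ge100$ be minimal such that $|\Rm|\le F^{-1/2}$ on $E_{a_1}$. There $\nabla F\ne0$, and integration along $V$ gives $F=r^2/4+O(1)$ and $g-\gamma=O(1/r)$ with uniform constants. So it suffices to bound $a_1$. Suppose that $a_1\to\infty$ along a sequence of solitons.

Fix a small $\epsilon$. Let $a_2\ge a_1-\frac72\log a_1$ be minimal such that $|\Rm|\le\epsilon a_1$ on $E_{a_2}$. Put
\[
b_0=A(F^{-1}+F^{-5/4}),\qquad b_1=\epsilon a_1e^{-(F-a_2)/2},
\]
with $A$ larger than twice the curvature of the cones at $r=1$. We have $\Delta_Vb_1\le-Fb_1/4$, and $(\Delta_V+1+CF^{-1/2})b_0<0$ for large $F$. On $E_{a_2}\setminus E_{a_1}$ we also have $Fb_1\ge\epsilon a_1^{1/4}/2$. So $b_0+b_1$ is a strict supersolution of $\Delta_V+1+C|\Rm|$ on $E_{a_2}$, and therefore $|\Rm|\le b_0+b_1$ there. If $a_2=a_1-\frac72\log a_1$, this gives $|\Rm|\le Ca_1^{-3/4}$ on $\partial E_{a_1}$, contradicting the choice of $a_1$. Hence $|\Rm|=\epsilon a_1$ at some point $x\in\partial E_{a_2}$.

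Multiply the metrics by $a_1$ and put $f=a_2-F$. The bound $|\Rm|\le b_0+b_1$ shows that the level sets in $E_{a_2}$ are uniformly equivalent to those of the cone, so the balls at $x$ are noncollapsed. Also $|\nabla F|^2\le F$ everywhere. By Lemma \ref{lem:bubble} we obtain a complete limit steady soliton with $N=1$ and $\Rm(x)\ne0$. It contains a region $\R^3\times\{f\le0\}$ on which $g=g_{\R^3}+df^2+O(e^{f/2})$ and $R=O(e^{f/2})$.

Fix $D$, and let $\xi\in\R^4$ with $|\xi|\le D\sqrt\tau$. Use in \eqref{eq:ell} the curve $(0,-\tau')+\xi\sqrt{\tau'/\tau}$, modified on a bounded time interval so that it stays in this region. At its endpoint, $\ell\le|\xi|^2/4\tau+o(1)$ as $\tau\to\infty$. So the reduced volume tends to $1$, which contradicts Lemma \ref{lem:perelman}(c).
\end{proof}

We fix this $r_0$, and the corresponding $r_1$ and $u_0\ge1$. The first part of the following lemma is an analogue of the Witten--Yau theorem \cite{WY99}, and the positivity of $R$ in its proof is due to Chan \cite{Cha23}.

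\begin{lem}\label{lem:flat}
Let $M$ be a complete gradient expanding soliton with an end asymptotic to $\gamma_\sigma$. If $R_{h_\sigma}>2$, then $M$ has no other end. If $\sigma=0$, then $M$ is the Gaussian soliton.
\end{lem}

\begin{proof}
Choose $b>0$ with $2+b^2<R_{h_\sigma}$. Let $d$ be the distance from $E_a$, for a large $a$, in the complete metric $(F+b)g$. Along the trajectories $\alpha'=\nabla d$ put
\[
m=F+1+b/2+F',\qquad\xi=\Delta d+m .
\]
Then $m\ge1$. By \eqref{eq:ray} with $\Phi=F/2$,
\[
\xi'\le-\tfrac14(\xi-m)^2+m-1=-\tfrac14\xi^2+\tfrac12\xi m-\tfrac14(m-2)^2 .
\]
On $\partial E_a$ we have $\Delta F=R+2$ and $R=(R_{h_\sigma}-6)/4a+O(a^{-2})$. Hence, up to $O(a^{-2})$,
\[
\Delta d=-R-2-\frac{b+2}{2a},\qquad m=2+\frac R2+\frac{(b+2)^2}{8a},\qquad\xi=\frac{2+b^2-R_{h_\sigma}}{8a}<0 .
\]
So $\xi'\le-\xi^2/4$, and minimizing trajectories have bounded duration. Their speed $\sqrt{F+b}$ grows at most linearly with distance, so $M\setminus E_a$ is bounded.

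Now let $\sigma=0$. Then $\Rm=O(r^{-4})$, hence $g-\gamma_0=O(r^{-4})$ and the mass is zero. The function $\varphi(F)=\int_0^1e^{-y(F-2)}dy$ satisfies $\Delta_V\varphi+\varphi=-R\varphi''$, and $\varphi''<\varphi/2$ for $F>0$. At a negative minimum of $R/\varphi$ we would have $0\le-2|\Ric|^2+R^2\varphi''/\varphi<0$. So $R\ge0$, and $M$ is Euclidean by the positive mass theorem \cite{SY79}.
\end{proof}

\section{The Modified Soliton Equations}

Let $L$ be large and let $\Lambda\ge10L$. We use the following smooth monotone functions.
\begin{itemize}
\item $\zeta(u)$ equals $1$ for $u\le u_0$ and $0$ for $u\ge u_0+1$.
\item $\chi(F)=\chi_0(F-L)$ equals $0$ for $F\le L+1$ and $1$ for $F\ge L+2$.
\item $\theta(u)$ equals $0$ for $u\ge e^{-L^3}$ and $1$ for $u\le e^{-2L^3}$, and $|u\theta'|\le CL^{-3}$.
\item $P(F)=\Lambda P_0(F/\Lambda)$, where $P_0$ is concave, $P_0(y)=y$ for $y\le\frac12$, and $P_0(y)=1$ for $y\ge2$.
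\end{itemize}
Define
\[
U(F,u)=(1-\zeta\chi)\big(1+F-(L+3)\theta\big)+\zeta\chi\,e^{2(F-L)}P(F).
\]
A \emph{solution} is a quadruple $(g,V,F,u)$ on $\R^4$, with $(g,V)$ modelled on some $\gamma_\sigma$ and $F-r^2/4,\ u-r^2/4\in D_0^\infty$, such that
\begin{equation}\label{eq:sys}
\Ric_V=\lambda g,\quad\lambda=-\tfrac12U_F,\qquad\Delta_VF=U-U_F,\qquad\Delta_Vu=u .
\end{equation}
Where $\zeta\chi=\theta=0$, these are the equations of an expanding soliton. The function $u$ decays away from the end and serves to measure depth. At great depth, $\theta$ removes the constant solution of the equation for $F$, which drives $F$ into the range where $\chi=1$. Directly from the definition,
\begin{equation}\label{eq:U}
U_F\ge1;\qquad U-U_F\le L+2\ \text{ if }\zeta=1;\qquad U-U_F\le-1\ \text{ if }\theta=1 .
\end{equation}

\begin{defn}
A solution is \textbf{admissible} if, after pulling back by an element of $\mathcal G$, it satisfies \eqref{eq:collar} on the \textbf{collar} $\{r\ge r_0\}$, and $F\le L$ on $\{r\ge r_0,\ u\le u_0+1\}$.
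\end{defn}

An admissible solution is an expanding soliton on the collar, so Lemma \ref{lem:end} applies. In particular $\zeta=1$ off the collar, and $\zeta'\chi\equiv0$.

The vector field $W=V+\nabla F$ is bounded. We show in Appendix A that
\begin{equation}\label{eq:W}
\tfrac12\Delta_V|W|^2=|\nabla W|^2-\lambda|W|^2+U_u\langle\nabla u,W\rangle .
\end{equation}

Write $p=|\nabla F|^2$ and $q=|\nabla\log u|^2$. Let $G(F)=Le^{\phi(F-L)}$, where $\phi$ is a fixed function with $\phi=0$ on $(-\infty,0]$, $0\le\phi''\le\frac1{10}$, and $\phi'=\frac94$ near $+\infty$.

\begin{lem}\label{lem:grad}
For large $L$, every admissible solution satisfies $F\ge0$, $p+q\le CG(F)$ and $|W|\le CL^{-3/2}$. Here $C$ is independent of $L$ and $\Lambda$.
\end{lem}

\begin{proof}
We have $\Delta_VF<0$ where $F<0$, so $F\ge0$. Note that $|U|,|U_F|,|U_{FF}|\le CG$. Let $A=\max p/G$ and $B=\max q/G$; these are attained because $G$ grows exponentially.

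The derivative $U_u$ vanishes unless $F\le L+2$. Hence $|U_u\nabla u|+|U_{uF}\nabla u|\le\epsilon\sqrt B$, where $\epsilon=CL^{-3/2}$. Apply the maximum principle to $|W|^2-\eta u$ and let $\eta\to0$. By \eqref{eq:W} and $\lambda\le-\frac12$, we get $|W|\le2\epsilon\sqrt B$.

The function $v=\log u$ satisfies $\Delta_Vv=1-q$, so
\[
\tfrac12\Delta_Vq=|\nabla^2v|^2-\langle\nabla q,\nabla v\rangle+\lambda q,\qquad\Delta v=1-q+\langle V,\nabla v\rangle .
\]
At the maximum of $q/G$ we have $\nabla q=q\phi'\nabla F$, $\Delta_Vq\le C(1+A)Gq$ and $|V|\le\sqrt{AG}+2\epsilon\sqrt q$. Since $|\nabla^2v|^2\ge\frac14(\Delta v)^2$, this gives $B\le C(1+A)$.

Suppose that $A\ge1$, and consider the maximum of $p/G$. There $\nabla F$ is an eigenvector of $\nabla^2F$ with eigenvalue $\phi'p/2$. Also
\[
\Delta F=U-U_F-p+\langle W,\nabla F\rangle=-p+O(\epsilon+1/A)p,\qquad\Delta_Vp\le(\phi''+\phi'^2+C/A)p^2 .
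\]
Bochner's formula now gives
\[
\tfrac14\phi'^2+\tfrac13(1+\tfrac12\phi')^2-\tfrac12(\phi''+\phi'^2)\le C(\epsilon+1/A).
\]
The left side equals $\frac13+\frac13\phi'-\frac16\phi'^2-\frac12\phi''$, which is at least $\frac16$. So $A\le C$.
\end{proof}

\begin{lem}\label{lem:depth}
For each $F_1$ there is $C=C(L,F_1)$, independent of $\Lambda$, with the following property. For an admissible solution, the set $\{u\le u_0,\ F\le F_1\}$ lies within distance $C$ of the collar and has volume at most $C$. Balls of radius $\rho\le1/C$ centered in it have volume at least $\rho^4/C$.
\end{lem}

\begin{proof}
Let $\Psi=F-(L+3)e^{2L^3}u$. By \eqref{eq:U}, $\Delta_V\Psi\le-1$ on $\{u\le u_0\}$, and $\Psi-F$ is bounded there. On a sublevel set of $\Psi$, Lemma \ref{lem:grad} gives a radius $\rho$ such that $V$ and $\lambda$ are bounded on $\rho$-balls.

If $B(x,\rho)\subset\{u\le u_0\}$, then $\Psi+c\,d(x,\cdot)^2$ is $\Delta_V$-superharmonic on this ball for a small $c$. So some point of $\partial B(x,\rho)$ has $\Psi\le\Psi(x)-c\rho^2$. Iterating, we join $x$ to the set $\{u=u_0\}$, which lies in a fixed annulus of the collar, by a chain of boundedly many such balls. Volume comparison along these chains gives both volume bounds.
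\end{proof}

\begin{prop}\label{prop:limit}
Any sequence of admissible solutions with $L\to\infty$, based at a fixed point of the collar, subconverges smoothly and equivariantly to a complete gradient expanding soliton. The limit has an end asymptotic to $\gamma_\sigma$, where $\sigma$ is the limit of the parameters.
\end{prop}

\begin{proof}
Use the coordinates of \eqref{eq:asym}, and enlarge $r_1$ so that $u\ge1$ on $\{r\ge r_1\}$. There $F-u$ is a bounded solution of $\Delta_Vv=v$. Hence $|F-u|\le mr_1/r$, where $m$ is its maximum on $\{r=r_1\}$. Since $|\nabla F|\le|V|+1$, we get $m\le m/2+C$. So $F$ is locally bounded on the end, independently of $L$.

By Lemma \ref{lem:grad}, $F\le L$ and $\theta=0$ within distance $c\sqrt L$ of the base point. On this ball $\Ric_V=-\frac12g$, $\Delta_VF=F$ and $|\langle W,\nabla F\rangle|\le1$. Thus $Y=p-F$ satisfies
\[
\tfrac12\Delta_VY\ge\tfrac14\big(Y-\langle W,\nabla F\rangle\big)^2+\tfrac12Y .
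\]
The distance from the base point satisfies $\Delta_Vd\le C+d/2$ for $d\ge1$, by \eqref{eq:ray}. The maximum principle with a cutoff in $d$ bounds $Y$ from above on each fixed ball. Hence $F$ and $V$ are bounded there, independently of $L$. Volume comparison and Lemma \ref{lem:bubble} give a complete smooth limit. It is gradient because $W\to0$.
\end{proof}

\begin{cor}\label{cor:open}
For large $L$ and all $\Lambda\ge10L$, admissibility is an open condition on solutions. Moreover, the only admissible solution with $\sigma=0$ is the Gaussian soliton with $F=u=r^2/4+2$, up to $\mathcal G$.
\end{cor}

\begin{proof}
Lemma \ref{lem:collar} applies to the limits in Proposition \ref{prop:limit}, and the estimates \eqref{eq:asym} are uniform. So for large $L$, the coordinates of \eqref{eq:asym}, extended along $V$ to $\{r\ge r_0\}$, satisfy \eqref{eq:collar} with a definite margin. Likewise $F\le L/2$ on $\{r\ge r_0,\ u\le u_0+2\}$. This proves openness.

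If $\sigma=0$, the limits are Gaussian by Lemma \ref{lem:flat}. So for large $L$ the complement of the end has bounded diameter, and $\zeta\chi=\theta=0$ everywhere. Then $W=0$ by \eqref{eq:W}, and Lemma \ref{lem:flat} applies to the solution itself.
\end{proof}

\section{Noncollapsing}

In Sections 5, 6 and 7 we fix a large $L$ and consider admissible solutions with $\Lambda\to\infty$. Constants may depend on $L$, but not on $\Lambda$. We work on the compact set
\[
\Omega=\{u\le u_0,\ F\ge L+2\},
\]
whose boundary lies in $\{F=L+2\}$.

Let $\omega$ be the $1$-form dual to $W$, and put $\mu=P'/2$. We now change notation: all quantities refer to the metric $\hat g=e^{2(F-L)}g$, and $V$ denotes $\nabla F+\omega^\sharp$. By Appendix A,
\begin{equation}\label{eq:hat}
\Ric_V=\mu\hat g-(dF\otimes\omega+\omega\otimes dF),\qquad\Delta_VF=-(P+2\mu).
\end{equation}
By Lemma \ref{lem:grad}, $|\omega|\le Ce^{-F}$ and $p=|\nabla F|^2\le Ce^{F/4}$. So, up to exponentially small errors, we have a shrinking soliton for $F\le\Lambda/2$ and a steady soliton for $F\ge2\Lambda$.

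Put
\[
N=\Lambda^2,\qquad t=F/N,\qquad S=P+6\mu-p,\qquad\beta=(2-e^{-F/\Lambda})/P .
\]
When $\omega=0$, the function $S$ is the scalar curvature. Note that $\mu'=O(\Lambda^{-1})$ and $\mu''=O(\Lambda^{-2})$ are supported in $I=[\Lambda/2,2\Lambda]$, and that $\int^FP^{-2}\le C+t$.

\begin{lem}\label{lem:scalar}
There is $K$ such that $p\le H:=P+6\mu+K\beta$ on $\Omega$. For each $T$,
\begin{equation}\label{eq:vol}
\int_{\{2\Lambda\le F\le TN\}}(H-p+\Lambda^{-1})\,d\!\vol\le C(T)\Lambda^2 .
\end{equation}
\end{lem}

\begin{proof}
We show in Appendix A that
\begin{equation}\label{eq:S}
\tfrac12\Delta_VS\le\mu S-\tfrac14S^2+3\mu'(4\mu-S)+3\mu''p+Ce^{-F/2}.
\end{equation}
Let $Y=-S$, and consider a positive interior maximum of $Y/\beta$. There $p\le P+3+Y$, so
\[
\Delta_V\beta/\beta\le2\mu-c1_I+C_0/P+C_0Y/P^2,
\]
with absolute constants $c$ and $C_0$. Since $\Delta_VY\le Y\Delta_V\beta/\beta$ at this point, \eqref{eq:S} gives
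\[
\tfrac12Y^2+cY1_I\le C_0Y/P+C_0Y^2/P^2+C\Lambda^{-1}(1+Y)1_I+Ce^{-F/2}.
\]
As $P\ge L$ and $\Lambda$ are large, $Y\le C/P$. On $\partial\Omega$, $Y$ is bounded. This proves the first claim.

Next let $\varphi(F)$ solve $\varphi'=-k\varphi$ with $\varphi(L+2)=1$, where $k=4\mu/P+(2K+2)/P^2$. Then $\varphi\ge c(T)\Lambda^{-2}$ for $t\le T$. For $F$ larger than a constant $F_1$,
\[
-\dv(\varphi\nabla F)=\varphi\big[(1-k)(H-p)+kH-4\mu-K\beta-\omega(\nabla F)\big]\ge\varphi\big[\tfrac12(H-p)+1/P\big].
\]
Integrate this against a cutoff in $F$ that passes from $0$ to $1$ on $[F_1,F_1+1]$. The cutoff term is bounded by Lemma \ref{lem:depth}.
\end{proof}

The next lemma carries the volume bound of Lemma \ref{lem:depth} into the steady region. For a curve in $\Omega$, define its \emph{excess} by
\[
\mathcal E=\int\big(\sqrt H\,|\alpha'|+F'\big)\,ds .
\]
The integrand is nonnegative. If $|\alpha'|^2=H$, it equals $e:=H+F'=\frac12(|\alpha'+\nabla F|^2+H-p)$. For any parametrization, it is at most this last expression. Note that $F$ increases by at most $\mathcal E$ along any part of the curve.

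\begin{lem}\label{lem:spray}
Let $\frac9{10}\le t(y)\le2$, and suppose that a curve of excess at most $C_0$ joins $y$ to $\{t=\frac12\}$. Then the points of $\{\frac14\le t\le\frac12\}$ that can be reached from $y$ with excess at most $C(C_0)$ fill a volume at least $c(C_0)\Lambda^3$.
\end{lem}

\begin{proof}
Let $d$ be the distance from $y$ in the metric $H\hat g$. The least excess is $\mathcal E=d+F-F(y)$. Along the trajectories $\alpha'=\nabla d$ put $\xi=\Delta_Vd-H+4\mu$. Let $\nu=\Lambda^{-1}e^{-F/\Lambda}+P^{-2}$. We show in Appendix A that, where $\xi\ge0$,
\begin{equation}\label{eq:xi}
\xi'\le2\mu\xi-\tfrac18\xi^2+C\nu(1+e).
\end{equation}
Since $P$ changes at the rate $2\mu(e-H)\le2\mu(e-P)$, the function $\eta=P\xi$ satisfies
\[
\eta'\le\frac eP\,\eta-\frac{\eta^2}{8\Lambda}+C\nu P(1+e).
\]
Using $1=(e-F')/H$ and $\int_{L}^{2N}\nu\,dF\le C$, we get $\int\nu P(1+e)\,ds\le C(1+\mathcal E)$. It takes a time at least $c\Lambda$ to reach $\{t\le\frac34\}$. So, along any minimizer in the interior of $\Omega$ with $\mathcal E\le\min P$,
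\begin{equation}\label{eq:xibound}
\xi\le C(1+\mathcal E)/P\qquad\text{where }t\le\tfrac34 .
\end{equation}
At such points $\Delta_V\mathcal E=\xi+K\beta$, hence $\Delta_V\log(1+\mathcal E)\le C_1/P$.

Let $\psi(F)$ satisfy $\psi'=2C_1/P^2$. It has bounded oscillation for $t\le1$, and $\Delta_V\psi\le-2C_1/P$. Also $\Delta_Ve^{F/2}<0$ for large $F$. Consider the minimum of
\[
\log(1+\mathcal E)+\psi+C_2e^{(F-3N/4)/2}\qquad\text{on }\{F_1\le F\le3N/4\}.
\]
For large $C_2$, comparison with the given point of $\{t=\frac12\}$ shows that the minimum is not on $\{F=3N/4\}$. It also shows that $\mathcal E\le C_3$ at the minimum, where $C_3$ does not depend on $F_1$. Now fix $F_1$ much larger than $L+C_3$. Minimizers of excess at most $C_3+1$ that end near this region stay in the interior of $\Omega$ and satisfy \eqref{eq:xibound}. So the function is strictly superharmonic at an interior minimum, which is impossible. The minimum is therefore on $\{F=F_1\}$. By Lemma \ref{lem:depth}, $\mathcal E\le C_3+1$ on a ball $B_0$ there, of volume at least $c$.

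Along minimizers ending in $B_0$, we have $\Delta d=\xi+e-4\mu+\omega(\alpha')$. Hence $(\log(J/P^2))'\le e+C/P$ where $t\le\frac34$. The right side has bounded integral, again because $1=(e-F')/H$. So the Jacobian in $\{\frac14\le t\le\frac12\}$ is at least $c\Lambda^2$ times the Jacobian in $B_0$. Each minimizer spends a bounded time in $B_0$, and a time at least $c\Lambda$ in $\{\frac14\le t\le\frac12\}$. Integrating over initial directions proves the lemma.
\end{proof}

From now on we use the metric $\hat g/\Lambda$, and rescale $S$, $K$ and $V$ accordingly. On $\{t\ge\frac18\}$ we have
\begin{equation}\label{eq:steady}
\Delta_VF=-N,\qquad S=N-|\nabla F|^2\ge-K,\qquad\int_{\{\frac18\le t\le T\}}(S+K+1)\le C(T)\Lambda,
\end{equation}
and $\Ric_V$ and $V-\nabla F$ are $O(e^{-cN})$. Parabolic neighborhoods refer to the family of pullbacks of the metric by the flow of $\nabla F$.

Let $\mathcal S(\kappa)$ be the class of complete steady gradient solitons with $R+|\nabla f|^2=1$ and $|\Rm|\le1/\kappa$, whose compact subsets embed in $\R^4$, and whose reduced volumes are at least $\kappa$ at all points and scales.

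\begin{prop}\label{prop:noncollapse}
For each $T$ there is $\kappa>0$ such that the following hold for large $\Lambda$, at points $x$ with $2\le t(x)\le T$.
\begin{enumerate}
\item[(a)] After multiplying the metric by $N$, any sequence of such points with $\Lambda\to\infty$ subconverges smoothly to a soliton in $\mathcal S(\kappa)$.
\item[(b)] $\Ric+\nabla^2F$ and $R-S$ are $O(e^{-cN})$, together with any fixed number of derivatives.
\item[(c)] If $|\Rm|\le\rho^{-2}$ on the backward parabolic neighborhood of $x$ of radius $\rho\le1$, then $\vol B(x,\rho)\ge\kappa\rho^4$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $\ell$ by \eqref{eq:ell}, with $F$ and $S$ in place of $f$ and $R$, using curves in $\{t\ge\frac18\}$. Let $\mathcal H=|\dot\alpha+\nabla F|^2+S+K\ge0$. Then
\[
|\dot F+N|\le\min(N,\mathcal H)+K+2\Lambda\sqrt{\mathcal H}.
\]
If $\int\sqrt{\tau'}\,\mathcal H$ is bounded, it follows that $t(\alpha(\tau'))=t(x)-\tau'+o(1)$. So for $\tau\le t(x)-\frac15$, minimizers with bounded $\ell$ stay away from $\{t=\frac18\}$. Their speed is polynomial in $N$. The proof of Lemma \ref{lem:perelman}(a) and (b) uses only the soliton equations along minimizers, so it applies with errors $o(1)$.

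In particular there is a minimizer with $\ell\le3$ at $\tau=t(x)-\frac13$. Its point $y$ at $\tau'=t(x)-1$ satisfies the hypothesis of Lemma \ref{lem:spray}. We obtain a subset of $\{\frac14\le t\le\frac12\}$ which has volume at least $c\Lambda$ in the present metric. Each of its points has $\ell\le C$ for some $\tau\ge1$. Changing the duration of the last part of the curve by at most $1/\Lambda$ changes $\ell$ by a bounded amount. By Fubini's theorem, there is $\tau\in[1,t(x)-\frac15]$ with $\vol\{\ell(\cdot,\tau)\le C\}\ge c$.

By Lemma \ref{lem:perelman}(a), we conclude:
\begin{quote}
for every $\tau\le1$, the minimizers with $|v|\le C$ contribute at least $c$ to the reduced volume.
\end{quote}
These satisfy $\alpha''=-\frac12\nabla F$. At $\tau=1/N$ they are therefore within $C/\Lambda$ of $x$, so $\vol B(x,C/\Lambda)\ge c\Lambda^{-4}$.

At this scale $F$ has bounded gradient. So the original metric of \eqref{eq:sys}, multiplied by a suitable constant, is uniformly equivalent to ours, and its $V$, $\lambda$ and $\nabla\lambda$ are bounded. Lemma \ref{lem:bubble} gives bounded geometry. This proves (a), since the displayed statement passes to the limit. Part (b) follows by interpolation.

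Finally, under the hypothesis of (c), Shi's estimates apply by (b). The minimizers with $|v|\le C$ then stay in the parabolic neighborhood for $\tau\le c\rho^2$. So (c) follows from the displayed statement, as in \cite[\S7.3]{Per02}.
\end{proof}

\section{Canonical Neighborhoods}

A \emph{$\kappa$-solution} is a complete nonflat three-dimensional ancient Ricci flow with bounded nonnegative curvature that is noncollapsed at all scales. For a fixed noncollapsing constant, pointed $\kappa$-solutions form a compact set up to scaling \cite[\S11]{Per02}. Write $Q=|\Rm|$. We call a point \emph{$\epsilon$-canonical} if, after rescaling by $Q$, its backward parabolic neighborhood of radius $1/\epsilon$ is $\epsilon$-close to the product of a line with a $\kappa$-solution. The gradient of the potential is required to point almost along the line, and the noncollapsing constant depends only on $\kappa$.

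We first treat complete solitons. The use of tangent flows here is similar to that in \cite{BCDMZ}.

\begin{lem}\label{lem:top}
For all $\kappa,\epsilon>0$ there is $\delta>0$ such that every point with $0<Q\le\delta$ of a soliton in $\mathcal S(\kappa)$ is $\epsilon$-canonical.
\end{lem}

\begin{proof}
We use Bamler's theory \cite{Bam20a,Bam20b,Bam20c}, which holds for complete flows with bounded curvature \cite[Appendix A]{Bam21}.

The conjugate heat kernel is at least $(4\pi\tau)^{-2}e^{-\ell}$. For large $A$, it gives mass at most $\kappa/2$ to the complement of the $A\sqrt\tau$-ball about an $H_4$-center. Since $\ell\ge0$, this ball has volume at least $c\tau^2$. By \cite[Theorem 8.1, Corollary 5.11]{Bam20a}, the Nash entropies are bounded below at all points and scales.

Consider any pointed sequence in $\mathcal S(\kappa)$, viewed at scales tending to infinity. A subsequence has a limit $\mathcal X$ for negative times. By \cite[\S2]{Bam20c}, the convergence is smooth on the regular part $\mathcal R$, and each slice $\mathcal R_t$ is connected and dense. A point is regular if and only if its tangent flows are Euclidean. The tangent flows, at points and at infinity, are limits of the same kind. They are shrinking solitons on orbifolds with isolated singularities \cite[Theorem 2.46]{Bam20c}.

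\smallskip\noindent\textbf{Step 1: tangent flows.}
On $\mathcal R$, the rescaled potential converges to a function whose gradient is parallel, of unit length and constant in time. Moving a bounded distance along it corresponds to a time shift tending to zero. So its flow preserves $\mathcal R$, which therefore splits off a line.

It follows that tangent flows have no orbifold points. By the classification of three-dimensional shrinkers \cite{CCZ08}, each is $\R^4$, $\R\times S^3/\Gamma'$, $\R^2\times S^2$, or a $\mathbb Z_2$-quotient of the last. The $\mathbb Z_2$-quotients contain a projective plane with a nowhere vanishing normal field. By Whitney's theorem they do not embed in $\R^4$, so they do not occur.

\smallskip\noindent\textbf{Step 2: derivative estimates.}
Let $\rho(x)$ be the largest radius such that $Q\le\rho^{-2}$ on the backward parabolic neighborhood of $x$ of that radius. If $Q(x_j)\to0$, then $\rho(x_j)\to\infty$. Indeed, an unrescaled limit has a point where $R=0$, so it is Ricci-flat, and it is flat by Lemma \ref{lem:bubble}.

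We claim that $R\rho^2\ge c$ where $Q$ is small and positive. Otherwise take a limit at the scales $\rho(x_j)$. By the strong maximum principle, $R\equiv0$ on $\mathcal R$. So the tangent flow at infinity is $\R^4$, and the Nash entropies tend to zero at every fixed rescaled scale. This contradicts the choice of $\rho$, by the $\epsilon$-regularity theorem \cite[Theorem 10.2]{Bam20a}. Shi's estimates now give, where $Q$ is small and positive,
\begin{equation}\label{eq:deriv}
Q\le CR,\qquad|\nabla R^{-1/2}|\le C,\qquad|\partial_tR^{-1}|\le C .
\end{equation}

\smallskip\noindent\textbf{Step 3: $\mathcal X$ is smooth.}
Suppose that $y$ is a singular point at a time $t_y<0$. The tangent flows at $y$ and at infinity are both nonflat. If both are $\R^2\times S^2$, then the Nash entropy at $y$ is constant. So before $t_y$ the flow is a shrinking soliton \cite[Theorem 2.18]{Bam20c}, namely the cylinder. Otherwise some earlier slice is the product of a line with an almost round space form. The flow then continues as a smooth product until that factor shrinks to a point.

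In both cases $\inf_{\mathcal R_t}R\to\infty$ as $t$ increases to some $t'\le t_y$. This is impossible, because $\mathcal R_{t'}$ is nonempty and $\mathcal R$ is open.

\smallskip\noindent\textbf{Step 4: bounded curvature.}
Thus $\mathcal X=\R\times\Sigma^3(t)$, where $\Sigma(t)$ is complete, ancient and noncollapsed. It has nonnegative curvature \cite{Che09}. Assume that it is nonflat. By \eqref{eq:deriv}, curvature is bounded on compact time intervals once it is bounded on each slice.

If a sectional curvature vanishes at some time, then up to that time $\Sigma$ is covered by the product of a line with an ancient surface. This surface has bounded curvature on each slice, since otherwise point-picking and Toponogov's theorem would produce a nonflat surface containing a line. So it is a round sphere \cite[\S11.3]{Per02}.

If instead a slice has positive and unbounded curvature, the same point-picking produces another limit of our kind that is nonflat and contains a line. It is a cylinder by the previous case. So the slice contains arbitrarily small necks, which is impossible \cite[Proposition 2.19]{MT07}. Hence $\Sigma$ is a $\kappa$-solution on each interval $(-\infty,t]$.

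\smallskip
Finally, let $0<Q(x_j)\to0$. By \eqref{eq:deriv}, the curvature near $x_j$ is controlled up to time $c/Q(x_j)$. Base the limit at that time, at the scale $Q(x_j)^{-1/2}$. It is nonflat, so Steps 3 and 4 prove the lemma.
\end{proof}

We return to $\Omega$. Suppose that $Q\le\rho^{-2}=o(N)$ on a parabolic neighborhood of radius $\rho$. There $|\nabla F|^2=(1+o(1))N$, and the Hessian of $F/\Lambda$ tends to zero at scale $\rho$. So local limits at that scale split off a line. Equip the level sets of $t$ with their induced metrics, and put $\partial_t=\nabla t/|\nabla t|^2$. On tangent vectors to the level sets,
\begin{equation}\label{eq:flow}
\mathcal L_{\partial_t}g=2N|\nabla F|^{-2}\nabla^2F=-2\Ric+o(\rho^{-2}).
\end{equation}
Thus the level sets converge locally to the three-dimensional factor of the limit flow.

\begin{prop}\label{prop:canonical}
For all $T$ and $\epsilon$ there is $\delta>0$ such that, for large $\Lambda$, every point with $3\le t\le T$ and $1/\delta\le Q\le\delta N$ is $\epsilon$-canonical.
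\end{prop}

\begin{proof}
We may assume that $\epsilon$ is small. By Lemma \ref{lem:top} and Proposition \ref{prop:noncollapse}(a), there is $\delta_0$ with the following property: for any fixed $\delta'>0$ and large $\Lambda$, points with $\delta'N\le Q\le\delta_0N$ are $\epsilon$-canonical. So if the proposition fails, there are noncanonical points $x_j$ with $Q_j=Q(x_j)\to\infty$ and $Q_j/N\to0$.

By point-picking in $t$, we may assume that all points with
\[
2Q_j\le Q\le\delta_0N,\qquad|t-t(x_j)|\le D_j/Q_j
\]
are $\epsilon$-canonical, where $D_j\to\infty$. At these points $Q^{-1/2}$ has bounded gradient and $Q^{-1}$ has bounded time derivative. Hence at each point of this time slab with $Q=o(N)$, the curvature is controlled on a two-sided parabolic neighborhood of radius $c\max(Q,Q_j)^{-1/2}$. Proposition \ref{prop:noncollapse} gives local smooth limits there. They satisfy $R\ge0$.

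Next we prove a Hamilton--Ivey estimate. Choose $\delta_j\to0$ so slowly that $Q_j=o(\delta_jN)$, and that points with $\delta_jN/10\le Q\le\delta_jN$ are $\epsilon_j$-canonical for some $\epsilon_j\to0$. Let $X$ be the negative part of the least eigenvalue of the curvature operator, normalized so that the eigenvalues sum to $R$. Rescale and shift so that $Q_j=1$ and $t(x_j)=0$. We claim that for fixed $D$ and large $j$,
\begin{equation}\label{eq:HI}
Z:=R_+/X+\log(1+1/X)\ge\log(t+D)-1
\end{equation}
on the region where $-D<t\le1$ and the unrescaled curvature is at most $\delta_jN$.

Otherwise, consider the minimum of $Z-\log(t+D)$. There $X(t+D)\ge e(1+X)$ and $Q\le C(D)X$. So this point stays away from $t=-D$. It also stays away from the upper curvature boundary, where $X=o(Q)$. Rescale by $Q$ at the point and take a local limit.

Let $a\ge b\ge-X$ be the curvature eigenvalues of the three-dimensional limit. Since $R\ge0$, Hamilton's ODE gives
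\[
X\dot R-R\dot X=a^2(X+b)+b^2(X+a)\ge\tfrac12X^3,\qquad X\dot R-R\dot X-X\dot X\ge X^3 .
\]
The quantity $X^2\dot Z$ is a convex combination of these two expressions, so $\dot Z\ge X/2$. The superlevel sets of $Z$ are convex. The maximum principle therefore gives $X(t+D)\le2$, a contradiction. If $X\to\infty$ in the units $Q_j=1$, the same computation applies to $R/X$ and is contradicted by $\dot Z>0$. This proves \eqref{eq:HI}. Letting $D\to\infty$, we see that all local limits at the scale of $x_j$ have nonnegative curvature.

For the level sets, we now have local curvature control, noncollapsing, nonnegative curvature of limits, and canonical neighborhoods at higher curvature. These are all the inputs to the rest of Perelman's proof \cite[Theorem 12.1]{Per02}, given in detail in \cite[Theorem 52.7, Steps 2--4]{KL08}. That argument uses the Ricci flow equation only on smooth local limits, where it holds by \eqref{eq:flow}. First, curvature is bounded at bounded distance, since otherwise part of a nonflat cone would be the final slice of a nonnegatively curved flow. Second, the limit slice has bounded curvature, since it cannot contain arbitrarily small necks. Third, the limit extends to all negative times by the Harnack inequality and the distance distortion estimate. So the limit at $x_j$ is the product of a line with a $\kappa$-solution, a contradiction.
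\end{proof}

It follows that $Q\le C(T)(R_++1)$ for $3\le t\le T$. Indeed, where $Q$ is comparable to $N$, this holds because nonflat solitons in $\mathcal S(\kappa)$ have $R>0$. It also follows that the geometry is bounded, to all orders, near points where $R$ is bounded.

\section{Extinction}

We first find a level set that can serve as initial data for a three-dimensional flow.

\begin{lem}\label{lem:time}
There is $A_1=A_1(L)$ with the following property. For any sequence of admissible solutions with $\Lambda\to\infty$, there are $t_j\in[4,5]$ and $A_j'\to\infty$ such that, for large $j$, the set $\{t=t_j\}$ has volume at most $A_1$ and contains no point with $A_1\le R\le A_j'$.
\end{lem}

\begin{proof}
On a $\kappa$-solution we have $2|\Ric|^2\le R^2$, with equality only on quotients of the cylinder. The Harnack inequality gives $|\nabla R|^2\le R\,\partial_tR$, and this is strict on the cylinder. By compactness there is $c>0$ such that
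\[
\Delta R-(1-k)|\nabla R|^2/R\ge k\,\partial_tR-(1-c)R^2\qquad\text{for all }k\in[0,\tfrac34].
\]
By Proposition \ref{prop:canonical}, this holds with a smaller $c$ at points of $\Omega$ with $3\le t\le6$ and $A\le R=o(N)$. Here $\partial_tR$ means $\langle\nabla F,\nabla R\rangle$, and $A=A(L)$.

Fix $A'>A$. Choose $\varphi(R)\ge0$ that vanishes for $R\le1$, equals $R^{3/4}$ on $[A,A']$, and is constant for $R\ge2A'$, with $k=R\varphi'/\varphi\in[0,\frac34]$ for $R\ge A$. Choose a cutoff $a(R)$ that equals $1$ for $R\le2A'$ and vanishes for large $R$, with $|Ra'|$ small. Since $\Delta F=-R$ up to a negligible error,
\[
\dv\big(\varphi\nabla F-a\varphi\nabla\log R\big)\le-\tfrac c2R\varphi+C(A).
\]
Integrate against a cutoff in $t$ supported in $[3,6]$. We have $|\nabla t|\le2/\Lambda$ and $\varphi\le C(R_++1)$. So \eqref{eq:steady} gives $\int_{\{4\le t\le5\}}R\varphi\le C\Lambda$ for large $\Lambda$, with $C$ independent of $A'$.

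By the coarea formula, there is a regular level set on which $\int(1+R\varphi)\le C$. A point of it with $A\le R\le A'/2$ contributes at least $cR^{1/4}$ to this integral, so $R\le C$ at such a point. Let $A'\to\infty$ slowly.
\end{proof}

We use the following facts about singular Ricci flows starting from closed orientable three-manifolds.
\begin{enumerate}
\item[(i)] They exist, and are limits of Perelman's flows with surgery \cite{KL17}.
\item[(ii)] Two $0$-complete Ricci flow spacetimes with isometric initial slices, which satisfy the $\epsilon_{\rm can}$-canonical neighborhood assumption at small scales, are isometric \cite[Theorem 1.3]{BK22}.
\item[(iii)] If the flow becomes extinct, then each component of the initial slice is a connected sum of spherical space forms and copies of $S^2\times S^1$. Indeed, the approximating flows with surgery acquire positive scalar curvature, and \cite{Per03a} applies.
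\item[(iv)] On such a manifold, the extinction time is bounded on compact sets of initial metrics \cite[Theorem 3.30]{BK19}. This rests on the finite extinction theorem \cite{Per03b,CM05}.
\end{enumerate}

\begin{thm}\label{thm:gap}
For each large $L$ there are $T$ and $\Lambda\ge10L$ such that every admissible solution with $t\le T$ on $\Omega$ satisfies $t\le T-1$ on $\Omega$.
\end{thm}

\begin{proof}
In Lemma \ref{lem:time}, the set $\{t=t_j,\ R\le A_1\}$ is a closed orientable three-manifold, possibly empty. Its volume, injectivity radius and curvature derivatives are controlled in terms of $L$. So all limits of such manifolds lie in a compact family depending only on $L$. By (iii) and (iv), there is $T_0=T_0(L)\ge6$ with the following property: a singular Ricci flow that starts from this family at a time in $[4,5]$ is either empty at time $T_0$ or never extinct. Put $T=T_0+2$.

Consider a sequence of admissible solutions with $\Lambda\to\infty$ and $t\le T$. For each $A$, the sets $\{t_j\le t\le T+1,\ R\le A\}$ have bounded geometry in the spacetime metric $dt^2+g|_{\ker dt}$, by Section 6. They have bounded volume by \eqref{eq:steady}. Pass to a subsequence and let $A\to\infty$. By \eqref{eq:flow}, these sets converge to a Ricci flow spacetime $\mathcal M$.

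By Lemma \ref{lem:time}, the initial slice of $\mathcal M$ belongs to the family above. The scalar curvature is proper on $\mathcal M$, so $\mathcal M$ is $0$-complete. It satisfies the canonical neighborhood assumption by Proposition \ref{prop:canonical}. By (ii), it is the singular Ricci flow of its initial slice. It is empty after time $T$, so it is already empty at time $T_0$. This means that $\min_{\{t=T_0\}}S\to\infty$ along the sequence.

On the compact set $\{t\ge T_0\}$ we have $\Delta_Vt=-1$, and $\Delta_VS\le-\frac12S^2+o(1)$ by \eqref{eq:S}. The function $S+t$ is strictly superharmonic, so $S\to\infty$ uniformly on this set. Then $1/S+t/4$ is strictly subharmonic, so $t\le T_0+o(1)$. Thus $t\le T-1$ for all large $\Lambda$.
\end{proof}

\section{Calculation of the Degree}

Fix a large $L$, and then $T$ and $\Lambda$ as in Theorem \ref{thm:gap}. Consider the space of pairs consisting of $\sigma\in[0,1]$ and a solution modelled on $\gamma_\sigma$, modulo $\mathcal G$, with the quotient topology. Let $\mathcal Z$ be the subset of admissible solutions with $F\le T\Lambda^2$ on $\{u\le u_0\}$.

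\begin{lem}\label{lem:proper}
The set $\mathcal Z$ is open and compact.
\end{lem}

\begin{proof}
Openness follows from Corollary \ref{cor:open} and Theorem \ref{thm:gap}.

For a sequence in $\mathcal Z$, Lemmas \ref{lem:grad}, \ref{lem:depth} and \ref{lem:bubble} bound the diameter and the geometry of $\{u\le u_0\}$. On the end we have \eqref{eq:asym}, and $|F-u|\le C/r$ by the barrier used in Proposition \ref{prop:limit}. These decay rates are better than those of our function spaces. So, after applying elements of $\mathcal G$, a subsequence converges in those spaces. The limit is admissible, because the margin in Corollary \ref{cor:open} is uniform.
\end{proof}

\begin{thm}\label{thm:degree}
The set $\mathcal Z$ contains a solution with $\sigma=1$.
\end{thm}

\begin{proof}
By Corollary \ref{cor:open}, the only point of $\mathcal Z$ with $\sigma=0$ is the Gaussian soliton. At this point the linearization of \eqref{eq:sys} in DeTurck gauge is triangular. Its diagonal entries are $\Delta+\frac12x\cdot\partial$ on $D^k_1$, and $\Delta+\frac12x\cdot\partial-1$ on $D^k_0$. They are invertible by Lemma \ref{lem:lunardi} and the maximum principle.

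By Lemma \ref{lem:chart}, there is a family of perturbations of \eqref{eq:sys}, depending on $\mathbf a\in\R^m$, whose space of solutions is an $(m+1)$-manifold near $\mathcal Z$. By Lemma \ref{lem:proper}, $\mathcal Z$ has a compact neighborhood $\mathcal K$ in this manifold with $\mathcal K\cap\{\mathbf a=0\}=\mathcal Z$.

Suppose that $\mathcal Z$ does not meet $\{\sigma=1\}$. For small $\mathbf a$, the fiber of $\mathcal K$ over $\mathbf a$ meets neither the frontier of $\mathcal K$ nor $\{\sigma=1\}$. By the implicit function theorem, it meets $\{\sigma=0\}$ transversely in exactly one point. By Sard's theorem, some such fiber is a compact one-manifold. It has exactly one boundary point, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
For each large $L$, Theorem \ref{thm:degree} gives an admissible solution modelled on $\gamma_1=dr^2+r^2h$. By Proposition \ref{prop:limit}, a sequence of these with $L\to\infty$ converges to a complete gradient expanding soliton $M$ with an end asymptotic to $\gamma_1$. The convergence is smooth and equivariant, so compact subsets of $M$ embed equivariantly in $\R^4$.

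If $M$ has no other end, then the complement of the end is compact. It is then equivariantly diffeomorphic to the corresponding part of the approximating solutions, so $M$ is equivariantly diffeomorphic to $\R^4$. For the corollary, lift the link metric to $S^3$ and take the quotient of $M$ by $\Gamma$.
\end{proof}

\appendix

\section{Derivation of the Identities}

\noindent\textbf{Equation \eqref{eq:W}.}
Let $\varpi$ be the antisymmetric part of $\nabla V$, and put $\mathcal A(X)=\Delta_VX+\varpi(X,\cdot)$. Applying $2\dv-\,d\operatorname{tr}$ to $\Ric_V=\lambda g$ gives
\begin{equation}\label{eq:V}
\Delta V+\Ric(V)=-2\nabla\lambda .
\end{equation}
This says that $\mathcal A(V)+\lambda V=-2\nabla\lambda$. Commuting derivatives gives $\mathcal A(\nabla F)=\nabla\Delta_VF+\lambda\nabla F$. Adding the two and using \eqref{eq:sys},
\[
\mathcal A(W)+\lambda W=\nabla U-U_F\nabla F=U_u\nabla u .
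\]
Now take the inner product with $W$.

\medskip\noindent\textbf{Equation \eqref{eq:hat}.}
For $\hat g=e^{2(F-L)}g$, the conformal change formulas give
\begin{gather*}
\widehat{\Ric}+\hat\nabla^2F=\Ric-\nabla^2F-(\Delta F+|\nabla F|^2)g=(\tfrac12U_F-U)g-\tfrac12\mathcal L_Wg-W(F)g,\\
\operatorname{Sym}\hat\nabla\omega=\tfrac12\mathcal L_Wg+W(F)g-(dF\otimes\omega+\omega\otimes dF),\\
\hat\Delta F-|dF|_{\hat g}^2-\langle\omega,dF\rangle_{\hat g}=e^{-2(F-L)}(U-U_F).
\end{gather*}
On $\Omega$ we have $U=e^{2(F-L)}P$, and \eqref{eq:hat} follows.

\medskip\noindent\textbf{Inequality \eqref{eq:S}.}
By \eqref{eq:hat} and Bochner's formula,
\begin{gather*}
\tfrac12\Delta_Vp=|\nabla^2F|^2-(\mu+2\mu')p+O(e^{-F/2}),\qquad\Delta F=4\mu-S+\omega(\nabla F),\\
\tfrac12\Delta_V(P+6\mu)=-(\mu+3\mu')(P+2\mu)+(\mu'+3\mu'')p .
\end{gather*}
Subtract, and use $|\nabla^2F|^2\ge\frac14(\Delta F)^2$ and $p=P+6\mu-S$.

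\medskip\noindent\textbf{Inequality \eqref{eq:xi}.}
In this paragraph, primes on $H,\mu,\beta$ and $Y:=H-4\mu$ denote derivatives in $F$. Apply \eqref{eq:ray} with $\Phi=H/2$. We have $\Delta d=\xi+e-4\mu+\omega(\alpha')$, and $F$ changes at the rate $e-H$. For $\xi\ge0$ this gives
\[
\frac{d\xi}{ds}\le2\mu\xi-\tfrac18\xi^2+(2\mu-Y')e+\big[\tfrac12\Delta_VH+(Y'-\mu)H-4\mu^2\big]+Ce^{-F/2}.
\]
Here $2\mu-Y'=-2\mu'-K\beta'=O(\nu)$. Using $P+2\mu=H-4\mu-K\beta$, the bracket equals
\[
-\mu'(H-p)+K\big(\tfrac12\beta'H+\mu\beta\big)+\big(3\mu'+\tfrac12K\beta'\big)(4\mu+K\beta)+\big(3\mu''+\tfrac12K\beta''\big)p .
\]
The first term is $O(\nu e)$, because $0\le H-p\le2e$. The second is $O(\nu)$, because $\beta'/\beta=-2\mu/P+O(\nu)$. The last two are also $O(\nu)$.

\section{Local Structure of the Space of Solutions}

\begin{lem}\label{lem:lunardi}
Let $a^{jl}$ be uniformly elliptic and bounded with all derivatives. Let $i\in\{0,1\}$ and $c\ge0$, with $c+i>0$. Then
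\[
a^{jl}\partial_j\partial_l+\tfrac12x\cdot\partial-c:D^k_i\to C^k_i
\]
is Fredholm of index zero. This remains true after adding lower order terms whose coefficients tend to zero at infinity with all derivatives.
\end{lem}

\begin{proof}
For $i=k=0$ the operator is an isomorphism by Lunardi's Schauder estimates \cite[Theorem 1]{Lun98}. Larger $k$ follow by differentiation. The lower order terms are compact. Conjugating by the weight replaces $c$ by $c+i/2$, up to such terms.
\end{proof}

Let $\mathbf k_1,\dots,\mathbf k_m$ be smooth, compactly supported, $\Gamma$-invariant triples on $\R^4$, each consisting of a symmetric $2$-tensor and two functions. For $\mathbf a\in\R^m$, add $\sum a_jw^*\mathbf k_j$ to the right sides of the three equations \eqref{eq:sys}, where $w$ is given by \eqref{eq:w}. The perturbed system is $\mathcal G$-invariant. Let $\mathcal N$ be its space of solutions modulo $\mathcal G$, with $\sigma$ and $\mathbf a$ allowed to vary.

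\begin{lem}\label{lem:chart}
For suitable $\mathbf k_j$, a neighborhood of $\mathcal Z$ in $\mathcal N$ is a Hausdorff topological $(m+1)$-manifold, with boundary over $\sigma\in\{0,1\}$. It is covered by finitely many smooth finite-dimensional charts in which $\sigma$ and $\mathbf a$ are smooth.
\end{lem}

\begin{proof}
\textbf{Step 1: the gauge.}
Fix a solution $z=(g_0,V_0,F_0,u^0)$ in $\mathcal Z$. Say that a nearby solution is \emph{in gauge} if $V=V_0+\tau$, where $\tau$ is the tension field of the identity from $g$ to $g_0$. A diffeomorphism $y=x+\eta$ puts a solution in gauge when $\tau(y)-dy(V)+V_0\circ y=0$. At $z$, the linearization of this equation in $\eta$ is $\mathcal A+\lambda$, in the notation of Appendix A. It is invertible on $D^k_1$, by Lemma \ref{lem:lunardi}, the maximum principle and $\lambda\le-\frac12$. So every solution near $z$ is put in gauge by a unique small $\eta$, which depends continuously on the solution.

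Suppose that $z_j$ and $\varphi_j^*z_j$ both converge. Near infinity, $\varphi_j$ is determined by the two maps $w$, so it converges there. Being isometries, the $\varphi_j$ then converge everywhere. Hence $\mathcal N$ is Hausdorff. If both limits are $z$, then $\varphi_j$ tends to the identity, because an isometry that is the identity near infinity is trivial. So the solutions in gauge near $z$ map homeomorphically onto a neighborhood in $\mathcal N$.

\smallskip\noindent\textbf{Step 2: the equations in gauge.}
In gauge, the perturbed system is a smooth equation for $(g,F,u)$ and $(\sigma,\mathbf a)$. It maps an open set of an affine space over $D^k_1\times D^k_0\times D^k_0$ to $C^k_1\times C^k_0\times C^k_0$, for a fixed large $k$. Near infinity its leading parts are those of Lemma \ref{lem:lunardi}, with $a=g^{-1}$ and $c=0,1,1$. By bootstrapping, its solutions lie in the spaces with $k=\infty$, and the topologies agree on them.

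The linearization in $(g,F,u)$ at $z$ is $\mathcal L=\mathcal L_0+\mathcal L_1$, where $\mathcal L_0$ is invertible and diagonal. The operator $\mathcal L_1$ is of lower order and compact, and its image lies in the closure of $C_c^\infty$. So $\mathcal L$ is Fredholm of index zero, and its image together with $C_c^\infty$ spans a dense subspace.

\smallskip\noindent\textbf{Step 3: transversality.}
A functional that annihilates the image of $\mathcal L$ restricts to a distributional solution of the adjoint system. This system has scalar principal part. Suppose that the functional also annihilates all invariant test sections supported in a far annulus, where $w$ is a coordinate system. Then it vanishes on $C_c^\infty$ by Aronszajn's unique continuation theorem, so it is zero.

Hence finitely many $w^*\mathbf k_j$ span the cokernel at $z$, and at nearby solutions. By compactness of $\mathcal Z$, one finite collection works everywhere on it. The implicit function theorem gives the charts.
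\end{proof}

\section{Smooth Cheeger--Gromov Convergence}

\begin{proof}[Proof of Lemma \ref{lem:bubble}]
A complete Ricci-flat four-manifold with Euclidean volume growth is ALE \cite{CN15,BKN89}, with some group $\Gamma'$ at infinity. If $\Gamma'$ is trivial, it is flat by volume comparison. Suppose that $\Gamma'$ is nontrivial and that a compact core embeds in $S^4$.

By the Mayer--Vietoris sequence the core is a rational homology ball, so it has Euler characteristic $1$ and signature $0$. By \cite{CH98}, $\Gamma'$ is the quaternion group or the binary icosahedral group. The $\eta$-invariants of the corresponding space forms have absolute values $3/4$ and $361/180$. But the Gauss--Bonnet and signature formulas for ALE spaces \cite{Nak90} give $|\eta|\le\frac23(1-1/|\Gamma'|)$. This is a contradiction.

For the second statement, suppose that there is a sequence of counterexamples. By point-picking and rescaling, we obtain larger and larger balls with $|\Rm|\le4$, and $|\Rm|=1$ at the center. Volume comparison gives a uniform Euclidean lower volume bound, hence an injectivity radius bound. After rescaling, $V$, $\lambda$ and $\nabla\lambda$ tend to zero. In harmonic coordinates, \eqref{eq:V} shows that $V\to0$ in $C^{1,\alpha}$. Hence $\Ric\to0$ in $C^\alpha$, and the metrics subconverge in $C^2$. The limit is complete, Ricci-flat and nonflat, it has Euclidean volume growth, and its compact subsets embed in $\R^4$. This contradicts the first statement.
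\end{proof}

\begin{thebibliography}{BCDMZ22}
\small
\bibitem[And08]{And08} M. Anderson, Einstein metrics with prescribed conformal infinity on 4-manifolds, Geom. Funct. Anal. 18 (2008).
\bibitem[Bam20a]{Bam20a} R. Bamler, Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.
\bibitem[Bam20b]{Bam20b} R. Bamler, Compactness theory of the space of super Ricci flows, Invent. Math. 233 (2023).
\bibitem[Bam20c]{Bam20c} R. Bamler, Structure theory of non-collapsed limits of Ricci flows, arXiv:2009.03243.
\bibitem[Bam21]{Bam21} R. Bamler, On the fundamental group of non-collapsed ancient Ricci flows, arXiv:2110.02254.
\bibitem[BC23]{BC23} R. Bamler and E. Chen, Degree theory for 4-dimensional asymptotically conical gradient expanding solitons, arXiv:2305.03154.
\bibitem[BCC26]{BCC26} R. Bamler, E. Chen and R. Conlon, A non-K\"ahler expanding Ricci soliton with a K\"ahler tangent cone at infinity, arXiv:2603.25082.
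\bibitem[BCDMZ22]{BCDMZ} R. Bamler, B. Chow, Y. Deng, Z. Ma and Y. Zhang, Four-dimensional steady gradient Ricci solitons with 3-cylindrical tangent flows at infinity, Adv. Math. 401 (2022).
\bibitem[BK19]{BK19} R. Bamler and B. Kleiner, Ricci flow and contractibility of spaces of metrics, arXiv:1909.08710.
\bibitem[BK22]{BK22} R. Bamler and B. Kleiner, Uniqueness and stability of Ricci flow through singularities, Acta Math. 228 (2022).
\bibitem[BKN89]{BKN89} S. Bando, A. Kasue and H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, Invent. Math. 97 (1989).
\bibitem[BDGW15]{BDGW15} M. Buzano, A. Dancer, M. Gallaugher and M. Wang, Non-K\"ahler expanding Ricci solitons, Einstein metrics, and exotic cone structures, Pacific J. Math. 273 (2015).
\bibitem[CCZ08]{CCZ08} H.-D. Cao, B.-L. Chen and X.-P. Zhu, Recent developments on Hamilton's Ricci flow, Surv. Differ. Geom. 12 (2008).
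\bibitem[Cha20]{Cha23} P.-Y. Chan, Curvature estimates and gap theorems for expanding Ricci solitons, arXiv:2001.11487.
\bibitem[CG18]{CG18} S.-Y. A. Chang and Y. Ge, Compactness of conformally compact Einstein manifolds in dimension 4, Adv. Math. 340 (2018).
\bibitem[CN15]{CN15} J. Cheeger and A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).
\bibitem[Che09]{Che09} B.-L. Chen, Strong uniqueness of the Ricci flow, J. Differential Geom. 82 (2009).
\bibitem[CM05]{CM05} T. Colding and W. Minicozzi, Estimates for the extinction time for the Ricci flow on certain 3-manifolds and a question of Perelman, J. Amer. Math. Soc. 18 (2005).
\bibitem[CD20]{CD20} R. Conlon and A. Deruelle, Expanding K\"ahler--Ricci solitons coming out of K\"ahler cones, J. Differential Geom. 115 (2020).
\bibitem[CH98]{CH98} J. Crisp and J. Hillman, Embedding Seifert fibred 3-manifolds and Sol$^3$-manifolds in 4-space, Proc. London Math. Soc. 76 (1998).
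\bibitem[Der16]{Der16} A. Deruelle, Smoothing out positively curved metric cones by Ricci expanders, Geom. Funct. Anal. 26 (2016).
\bibitem[DOS26]{DOS26} A. Deruelle, T. Ozuch and F. Schulze, Non self-similar solutions to the Ricci flow coming out of metric cones, arXiv:2611.16976.
\bibitem[FIK03]{FIK03} M. Feldman, T. Ilmanen and D. Knopf, Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons, J. Differential Geom. 65 (2003).
\bibitem[GS18]{GS18} P. Gianniotis and F. Schulze, Ricci flow from spaces with isolated conical singularities, Geom. Topol. 22 (2018).
\bibitem[HP26]{HP26} S. Huang and Z. Peng, Pseudolocality and strong uniqueness for complete Ricci flows, arXiv:2610.18364.
\bibitem[Ilm94]{Ilm94} T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, Mem. Amer. Math. Soc. 108 (1994).
\bibitem[KL08]{KL08} B. Kleiner and J. Lott, Notes on Perelman's papers, Geom. Topol. 12 (2008).
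\bibitem[KL17]{KL17} B. Kleiner and J. Lott, Singular Ricci flows I, Acta Math. 219 (2017).
\bibitem[LW17]{LW17} J. Lott and P. Wilson, Note on asymptotically conical expanding Ricci solitons, Proc. Amer. Math. Soc. 145 (2017).
\bibitem[Lun98]{Lun98} A. Lunardi, Schauder theorems for linear elliptic and parabolic problems with unbounded coefficients in $\R^n$, Studia Math. 128 (1998).
\bibitem[MT07]{MT07} J. Morgan and G. Tian, Ricci Flow and the Poincar\'e Conjecture, Clay Math. Monogr. 3 (2007).
\bibitem[Nak90]{Nak90} H. Nakajima, Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem, Adv. Stud. Pure Math. 18-I (1990).
\bibitem[NW24]{NW24} J. Nienhaus and M. Wink, Cohomogeneity one expanding Ricci solitons, in: Expanding Ricci solitons on trivial vector bundles, as cited in \cite{Raj25} (2024).
\bibitem[Per02]{Per02} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
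\bibitem[Per03a]{Per03a} G. Perelman, Ricci flow with surgery on three-manifolds, arXiv:math/0303109.
\bibitem[Per03b]{Per03b} G. Perelman, Finite extinction time for the solutions to the Ricci flow on certain three-manifolds, arXiv:math/0307245.
\bibitem[Raj25]{Raj25} A. Rajan, Cohomogeneity one expanding Ricci solitons and the expander degree, arXiv:2510.15192.
\bibitem[SY79]{SY79} R. Schoen and S.-T. Yau, Proof of the positive-action conjecture in quantum relativity, Phys. Rev. Lett. 42 (1979).
\bibitem[SS13]{SS13} F. Schulze and M. Simon, Expanding solitons with non-negative curvature operator coming out of cones, Math. Z. 275 (2013).
\bibitem[WY99]{WY99} E. Witten and S.-T. Yau, Connectedness of the boundary in the AdS/CFT correspondence, Adv. Theor. Math. Phys. 3 (1999).
\bibitem[Zha09]{Zha09} Z.-H. Zhang, On the completeness of gradient Ricci solitons, Proc. Amer. Math. Soc. 137 (2009).
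\end{thebibliography}

\end{document}
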